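\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{ex}[df]{Example}

\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\boom}{\quad$\square$\medskip}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ot}{\otimes}
\newcommand{\da}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}}
\let\phi=\varphi

\begin{document}

\title{{\bf DOUBLES OF LIE BIALGEBROIDS AND THE QUANTIZATION OF DYNAMICAL
$r$--MATRICES}
\thanks{2020 {\em Mathematics Subject Classification.}
Primary 17B37. Secondary 16T25, 17B38, 17B62, 18M15, 53D17.}}
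\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{INTRODUCTION}

The double of a Lie bialgebra, due to Drinfel'd \cite{D87}, has proved to be
the key to quantization. Etingof and Kazhdan \cite{EK} attach a Manin triple
to any solution of the classical Yang--Baxter equation and, from two Verma
modules over the double, build a solution of the quantum equation.

Our subject is the same problem for the dynamical equations of Gervais and
Neveu \cite{GN} and Felder \cite{Felder}, where Lie bialgebras give way to Lie
bialgebroids. Let $\h$ be an abelian Lie algebra with basis $x_i$, let
$\la_i$ be the corresponding coordinates on $\h^*$, and let $V$ be a finite
dimensional diagonalizable $\h$--module. The unknowns are meromorphic
functions of $\la\in\h^*$ with values in $\End_\h(V\ot V)$. The classical
equation is
\begin{multline}\label{eq:C}
\sum_i\big(x_i^{(1)}\da_ir^{23}-x_i^{(2)}\da_ir^{13}+x_i^{(3)}\da_ir^{12}\big)\\
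+[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=0,
\end{multline}
where $\da_i=\da/\da\la_i$, and the quantum equation is
\begin{equation}\label{eq:Q}
R^{12}(\la+\hbar h^{(3)})R^{13}(\la)R^{23}(\la+\hbar h^{(1)})
=R^{23}(\la)R^{13}(\la+\hbar h^{(2)})R^{12}(\la).
\end{equation}
Here $h^{(k)}$ stands for the weight of the $k$th factor, and $\hbar$ is the
negative of the step used in \cite{EV2}. If a formal series
$R=1+\hbar r+\cdots$ satisfies (\ref{eq:Q}), then $r$ satisfies (\ref{eq:C}),
and $R$ is called a quantization of $r$. The converse is stated as a
conjecture in Etingof's address to the 2002 International Congress
\cite{E02}. We prove this conjecture: {\em every meromorphic solution of
{\rm(\ref{eq:C})} has a quantization with meromorphic coefficients.} The
symmetric part $t=r+r^{21}$ is not assumed to be zero, constant or invariant.

Earlier work on the problem is of two kinds. Firstly, the solutions attached
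to semisimple Lie algebras have been quantized explicitly, by the exchange
construction \cite{EV3} and by linear equations for a dynamical twist
\cite{ABRR}, \cite{JKOS}, \cite{ESS}. Enriquez and Etingof \cite{EE} treated
further families, with nonabelian $\h$. Secondly, there are existence
theorems for skew--symmetric solutions. Xu \cite{Xu2} used Fedosov's method
under a splitting hypothesis, Calaque \cite{Cal} treated formal power series
solutions in the reductive case, and Alekseev and Calaque \cite{AC} treated
symplectic solutions. We know of no general existence theorem for $t\neq0$,
apart from the constant case of \cite{EK}.

Etingof and Varchenko \cite{EV1} showed that solutions of (\ref{eq:C}) with
constant invariant $t$ define Poisson groupoids, and hence Lie bialgebroids in
the sense of \cite{MX}; see also \cite{BK}, \cite{LX}. It is therefore natural
to look for a double. However the double of a Lie bialgebroid on $M$ is not a
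Lie algebroid on $M$. It may be taken to be a Courant algebroid \cite{LWX} or
a double Lie algebroid \cite{Mack}, and Mackenzie \cite[\S5]{Mack} traces the
absence of a single Lie algebroid structure to the core $T^*M$ of the latter.
In the dynamical case $T^*M=M\times\h$ lies in both halves of the bialgebroid.
Identifying the two copies does give a Lie algebroid, which we construct
directly in \S\ref{sect:double}.

The two halves are then no longer complementary. In consequence the method of
\cite{EK}, which we use in \S\ref{sect:zero} in the form given to it in
\cite{LS}, \cite{Sev}, sees only vectors of weight zero. In
\S\ref{sect:weights} we extend it to all weights. This gives a product of the
kind which underlies dynamical twists (compare \cite{EV3}, \cite{DM},
\cite{KS}), but with two defects. The weights act on $\la$ by deformed
translations, and associativity holds only up to a 3--cocycle.

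On a convex domain both defects can be removed by integration. For meromorphic
functions this would introduce periods, and the main work of the paper, in
\S\ref{sect:obs}, is to remove them algebraically. For the first we take a
trace with respect to a flat connection of
Knizhnik--Zamolodchikov--Bernard type. For the second we take determinants on
highest weight spaces, an argument in the spirit of \cite{Vafa}.

In \S\ref{sect:R} we obtain a dynamical twist in the enveloping algebra
(Theorem~\ref{thm:twist}) and deduce the conjecture (Theorem~\ref{thm:conj}).
When $t$ is constant and invariant we obtain more: the quantization is given
by differential polynomials in $r$, and so has no new poles
(Theorem~\ref{thm:univ}).

All series in $\hbar$ are formal. We do not treat spectral parameters, or an
$\h$ which is nonabelian or fails to act diagonalizably.

\section{THE DOUBLE OF A DYNAMICAL $r$--MATRIX}\label{sect:double}

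Throughout, $\g$ is a finite dimensional complex Lie algebra and $\h$ is an
abelian subalgebra, with basis $x_1,\dots,x_n$, whose adjoint action is
diagonalizable. Coefficients lie in a commutative unital $\C$--algebra $\OO$
with commuting derivations $\da_1,\dots,\da_n$ and elements $\la_j$ such that
$\da_i\la_j=\delta_{ij}$. For a linear form $\mu$ on $\h$ or $\g$ we put
$\da_\mu=\sum\mu(x_i)\da_i$. Shifts of $\la$ are defined by Taylor's formula.

By a {\em Lie algebroid} we mean a Lie--Rinehart algebra over $\OO$, free of
finite rank, with anchor taking values in $T=\bigoplus\OO\da_i$. Tensor
products and duals of $\OO$--modules are over $\OO$.

\begin{df}
A {\em classical dynamical $r$--matrix} is an element
$r\in\OO\ot(\g\ot\g)^\h$ which satisfies {\rm(\ref{eq:C})}.
\end{df}

Fix such an $r$, put $t=r+r^{21}$, and assume one of the following.
\begin{itemize}
\item[(F)] $\OO$ is a field.
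\item[(C)] $t$ is constant and $\g$--invariant.
\end{itemize}
Let $E=T\oplus(\OO\ot\g)$ be the trivial Lie algebroid, and put
$$
\Lambda=r+\sum_i(x_i\ot\da_i-\da_i\ot x_i)\in E\ot E.
$$
For $\alpha\in E^*$ write $\Lambda_+\alpha=(\alpha\ot1)\Lambda$ and
$\Lambda_-\alpha=-(1\ot\alpha)\Lambda$, and define $r_\pm$ likewise. Then
$\Lambda_+-\Lambda_-=t$. The module $E^*$ is spanned by the $d\la_i$ and the
constant forms $\xi\in\g^*$, and
$$
\Lambda_\pm d\la_i=-x_i,\qquad \Lambda_\pm\xi=\da_\xi+r_\pm\xi.
$$

Consider a Lie algebroid $A$ in which the kernel $\dd$ of the anchor contains
$\h$ as an abelian subalgebra. Suppose given subalgebroids $A_+,A_-$ and an
element $\Pi=\sum a_j\ot a^j\in A_+\ot A_-$ of weight zero. We impose three
conditions.

\subsection{Condition I}
{\em $A_++A_-=A$ and $A_+\cap A_-=\OO\h$. Each of $A_+,A_-,\dd$ has a basis of
weight vectors which includes $x_1,\dots,x_n$, and the $\da_i$ lift to
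elements of $A$ of weight zero.}

\subsection{Condition II}
{\em $\Omega=\Pi+\Pi^{21}$ lies in $\dd\ot\dd$ and is $A$--invariant.}

\subsection{Condition III}
{\em There is a morphism $p\colon A\to E$, equal to the identity on $\h$, such
that $(p\ot p)\Pi=\Lambda$.}

\begin{df}
A {\em double} of $r$ is a system $(A,A_+,A_-,\Pi,p)$ satisfying Conditions
{\rm I, II, III}.
\end{df}

For $f\in\OO$, Condition~II gives $\sum a_j(f)a^j=-\sum a^j(f)a_j$. This
element therefore lies in $A_+\cap A_-$, and applying $p$ we find
\begin{equation}\label{eq:anchor}
\sum_j a_j(f)\,a^j=-\sum_j a^j(f)\,a_j=-\sum_i\da_i(f)\,x_i.
\end{equation}

\begin{thm}\label{thm:double}
Under either {\rm(F)} or {\rm(C)}, $r$ has a double.
\end{thm}

\pf
The algebroid $E$ acts on $\OO\ot\g\ot\g$. Let $B\subseteq E$ be the
subalgebroid of elements which annihilate $t$; in case (C), $B=E$.
Symmetrizing (\ref{eq:C}) in the last two factors, and then in the first two,
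gives
$$
\sum x_i^{(1)}\da_it^{23}+[r^{12}+r^{13},t^{23}]=0,\qquad
\sum x_i^{(3)}\da_it^{12}+[t^{12},r^{13}+r^{23}]=0.
$$
So $\Lambda_\pm\xi\in B$ for all $\xi\in\g^*$, and clearly $\h\subseteq B$.
Hence $B$ is transitive and $\Lambda\in B\ot B$. If $K$ is the kernel of the
anchor of $B$, then $t$ is a $B$--invariant element of $S^2K$.

Write $L$ for the action of $B$ on $K^*$. By invariance of $t$, the formula
$[\xi,\eta]=L_{t\xi}\eta$ defines a Lie bracket on $K^*$ for which $B$ acts by
derivations. Let $A=B\ltimes K^*$, so that
$$
[(b,\xi),(b',\eta)]=([b,b'],\,L_b\eta-L_{b'}\xi+L_{t\xi}\eta).
$$
Then $p(b,\xi)=b+t\xi$ is a morphism. On $\dd=K\oplus K^*$ define the
nondegenerate form
$$
\langle(y,\xi),(y',\eta)\rangle=\xi(y')+\eta(y)+t(\xi,\eta).
$$
It is $B$--invariant. It is also $K^*$--invariant, because
$\langle[\zeta,u],u'\rangle=\zeta([pu,pu'])$ is skew--symmetric in
$u,u'\in\dd$.

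Define $\ell\colon B^*\to A$ by $\ell(\alpha)=(\Lambda_-\alpha,\alpha|_K)$.
It is $\h$--equivariant. It is injective, since the forms vanishing on $K$ are
spanned by the $d\la_i$, and $\ell(d\la_i)=-x_i$. Put
$$
A_+=B,\qquad A_-=\ell(B^*),\qquad \Pi=\sum_j b_j\ot\ell(b^j),
$$
where $b_j,b^j$ are dual bases of $B,B^*$. Then $A_++A_-=A$ and
$A_+\cap A_-=\OO\h$. The bases and lifts in Condition~I exist by linear algebra
in case (F), and come from weight bases of $\g$ and $\g^*$ in case (C).

If $k_a,k^a$ are dual bases of $K,K^*$, then $\Pi=\sum k_a\ot k^a-\Lambda^{21}$.
Hence
$$
\Omega=\sum(k_a\ot k^a+k^a\ot k_a)-t,
$$
which is the inverse of the invariant form above. This gives Condition~II.
Condition~III holds because $p\ell=\Lambda_+$.

It remains to show that $A_-$ is closed under the bracket. It is spanned by
$\h$, which normalizes it, and the $\ell(\xi)$ for constant $\xi\in\g^*$. For
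two constant forms $\xi,\eta$ put
$\zeta=\ad^*_{r_+\xi}\eta-\ad^*_{r_-\eta}\xi$. Then
$$
[\ell\xi,\ell\eta]=
(\da_\xi r_-\eta-\da_\eta r_-\xi+[r_-\xi,r_-\eta],\ \zeta|_K).
$$
Since $r$ has weight zero, $\zeta$ vanishes on $\h$, and so
$\Lambda_-\zeta=r_-\zeta$. Applying $1\ot\xi\ot\eta$ to (\ref{eq:C}) gives
$$
\da_\xi r_-\eta-\da_\eta r_-\xi+[r_-\xi,r_-\eta]
=r_-\zeta-\sum_i\da_i\big(r(\xi,\eta)\big)x_i.
$$
Thus $[\ell\xi,\ell\eta]-\ell\zeta\in\OO\h\subseteq A_-$.
\boom

\section{PRELIMINARY CASE: WEIGHT ZERO}\label{sect:zero}

Fix a double of $r$, and let $\UU$ be the enveloping algebra of $A$. By
Rinehart's theorem \cite{Rin}, the ordered monomials in any basis of $A$ form a
basis of $\UU$ as a left $\OO$--module. We refer to this as PBW. Modules over
$\UU$ may be tensored over $\OO$, with unit object $\OO$, and $\Omega$ acts on
each $V\ot W$ as a morphism of modules. The operators $\Omega^{ij}$ satisfy
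$$
[\Omega^{ij},\Omega^{kl}]=0,\qquad [\Omega^{ij},\Omega^{ik}+\Omega^{jk}]=0
\qquad(i,j,k,l\mbox{ distinct}).
$$
Drinfel'd \cite{D91} proved that there is a series $\Phi$ in two variables,
the exponential of a Lie series without linear term, for which these relations
imply the pentagon and hexagon axioms for
$$
\Phi=\Phi(\hbar\Omega^{12},\hbar\Omega^{23})\colon(U\ot V)\ot W\to U\ot(V\ot W),
\qquad \beta=P\,e^{\hbar\Omega/2}.
$$
Here $P$ is the flip. We thus have a braided monoidal category $\CC$, whose
objects are $\UU$--modules and in which $\Hom(V,W)=\Hom_\UU(V,W)[[\hbar]]$.
Associators are omitted from identities between morphisms when no confusion
can arise. For given vectors $v,w$ we write $\Pi(v\ot w)=\sum a_jv\ot a^jw$.

Let $M_\pm=\UU/\UU A_\pm$, with generators $1_\pm$. Since
$\Omega=\Pi+\Pi^{21}$, it annihilates $1_+\ot1_+$ and $1_-\ot1_-$. Therefore
$1_\pm\mapsto1_\pm\ot1_\pm$ makes $M_\pm$ a cocommutative coalgebra in $\CC$.
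Let $Q=M_+\ot M_-$, with coproduct
$\Delta=(1\ot\beta_{M_+,M_-}\ot1)(\Delta_+\ot\Delta_-)$. By Condition~I and
PBW, the vector $1_Q=1_+\ot1_-$ identifies the module $Q$ with $\UU/\UU\h$.
Since $\Phi\equiv1\bmod\hbar^2$,
\begin{equation}\label{eq:DQ}
\Delta(1_Q)\equiv(1+\hbar\Pi/2)(1_Q\ot1_Q)\mod\hbar^2.
\end{equation}

For any module $N$ define
$$
c_N=(\beta_{M_+,N}\ot1)(1\ot\beta_{N,M_-}^{-1})\colon Q\ot N\to N\ot Q.
$$
Thus $M_+$ passes over $N$, and $M_-$ passes under it. This is natural in $N$,
and
\begin{gather*}
c_{N\ot N'}=(1\ot c_{N'})(c_N\ot1),\qquad c_Q\Delta=\Delta,\\
(1\ot\Delta)c_N=(c_N\ot1)(1\ot c_N)(\Delta\ot1).
\end{gather*}
For the second equation, note that the crossing in $\Delta$ is cancelled by
one of the four crossings in $c_Q$. Two others are absorbed by the
cocommutativity of $M_\pm$, and the last is again the crossing in $\Delta$.
So $Q$ is a cocommutative coalgebra in the centre of $\CC$.

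We use the standard consequences of this; compare \cite{Sch}. Let
$\rho\colon N\to Q\ot N$ be a left coaction, and put $\rho'=c_N\rho$. Then
$$
(\rho\ot1)\rho'=c_{Q\ot N}(1\ot\rho)\rho=(1\ot c_N)(\Delta\ot1)\rho
=(1\ot\rho')\rho.
$$
Applying $c_N\ot1$ shows that $\rho'$ is a right coaction. Thus every left
comodule is a bicomodule, and a morphism is left colinear if and only if it is
right colinear.

Let $Z=\Hom(Q,\OO)$, an algebra under convolution. It is commutative because
$c_Q\Delta=\Delta$. Evaluation at $1_Q$ identifies it with $\OO[[\hbar]]$, the
product being that of $\OO$ modulo $\hbar$. Each $z\in Z$ defines two colinear
endomorphisms of any comodule,
$$
z^L=(z\ot1)\rho,\qquad z^R=(1\ot z)\rho',
$$
which commute with all colinear maps. They coincide on $Q$.

\begin{lem}\label{lem:mono}
On the comodule $Q\ot V$ one has $z^R=m_Vz^Lm_V^{-1}$, where
$m_V=1_{M_+}\ot\beta_{V,M_-}\beta_{M_-,V}$.
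\end{lem}

\pf
Let $e$ be the common value of $z^L$ and $z^R$ on $Q$. On $Q\ot V$ we have
\begin{gather*}
z^L=e\ot1=\beta_{Q,V}^{-1}(1\ot e)\beta_{Q,V},\\
z^R=(1\ot1\ot z)(1\ot c_V)(\Delta\ot1)=c_V^{-1}(1\ot e)c_V,
\end{gather*}
and $c_V^{-1}\beta_{Q,V}=m_V$.
\boom

\section{COMODULES OF ARBITRARY WEIGHT}\label{sect:weights}

We may extend scalars from $\C$ to a commutative algebra $S$; then $Z$ becomes
$Z_S=(\OO\ot S)[[\hbar]]$. For a linear map $\mu\colon\h\to S$, let $L_\mu$ be
the module generated by $1_\mu$ with relations $x1_\mu=\mu(x)1_\mu$ for
$x\in\h$. Thus $\Hom(L_\mu,V)=V[\mu][[\hbar]]$, where $V[\mu]$ is the space of
vectors of weight $\mu$.

We call $\mu_1,\dots,\mu_m$ {\em generic} if $S=S(\h)^{\ot m}$ and $\mu_k$ is
the inclusion of $\h$ in the $k$th factor. In that case
$L_{\mu_1}\ot\dots\ot L_{\mu_m}=\UU^{\ot m}$, with $S$ acting by right
multiplication. All choices below are made for generic weights and then
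specialized. They therefore depend polynomially on the weights in each order
of $\hbar$.

Modulo $\hbar$, $Q$ is an ordinary coalgebra over $\OO$, and
$1_\mu\mapsto1_Q\ot1_\mu$ makes $L_\mu$ a comodule. By PBW, with the $x_i$
placed last, this comodule is the cofree comodule $Q\ot S$. It follows that,
modulo $\hbar$ and for any right comodule $N$,
\begin{equation}\label{eq:cobar}
H^k\big(N\ot Q^{\ot\bullet}\ot L_\mu\big)=0\quad(k>0),\qquad H^0\cong N\ot S,
\end{equation}
where the differential is that of the cobar complex. In our applications these
complexes are direct sums of their weight components, so the vanishing holds
in each weight separately.

\begin{prop}\label{prop:coaction}
There is a coaction $\rho\colon L_\mu\to Q\ot L_\mu$ in $\CC$ such that,
modulo $\hbar^2$,
$$
\rho(1_\mu)\equiv(1+\hbar\Pi/2)(1_Q\ot1_\mu),\qquad
\rho'(1_\mu)\equiv(1+\hbar\Pi/2)(1_\mu\ot1_Q).
$$
\end{prop}

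\pf
The first formula defines a morphism, because $\Pi$ has weight zero. It is
coassociative modulo $\hbar^2$: by (\ref{eq:DQ}), both sides have first order
term $\frac12(\Pi^{12}+\Pi^{13}+\Pi^{23})$.

Suppose that $\rho$ is coassociative modulo $\hbar^k$. The leading term of
$(\Delta\ot1)\rho-(1\ot\rho)\rho$ is a 2--cocycle in
$\Hom_\UU(L_\mu,Q^{\ot\bullet}\ot L_\mu)$. Evaluation at $1_\mu$ identifies this
complex with the component of weight $\mu$ in (\ref{eq:cobar}), for $N=\OO$.
So the cocycle is a coboundary, and is removed by changing $\rho$ in order
$\hbar^k$. The limit is coassociative. It is counital, since its composite with
the counit is an idempotent congruent to $1$.

Finally, apply $c$ to $1_Q\ot1_\mu$. Before the flip, the crossing with $M_+$
contributes $\hbar\Pi^{21}/2$ and the crossing with $M_-$ contributes
$-\hbar\Pi/2$. This gives the formula for $\rho'$.
\boom

\begin{df}
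A morphism $L_{\mu_1+\dots+\mu_m}\to L_{\mu_1}\ot\dots\ot L_{\mu_m}$ is
{\em balanced} if it is left colinear for the coaction on the first factor,
and equalizes $\rho'$ on each factor with $\rho$ on the next.
\end{df}

By naturality of $c$, a balanced morphism is also right colinear for the
coaction on the last factor. Hence substituting one balanced morphism into a
factor of another gives a balanced morphism.

\begin{prop}\label{prop:balanced}
{\rm(i)} There is a balanced $\phi_{\mu,\nu}\colon L_{\mu+\nu}\to L_\mu\ot L_\nu$
with
$\phi_{\mu,\nu}(1_{\mu+\nu})\equiv(1+\hbar\Pi/2)(1_\mu\ot1_\nu)\bmod\hbar^2$.

{\rm(ii)} Let $\psi$ be balanced, and suppose that modulo $\hbar$ it sends the
generator to $1_{\mu_1}\ot\dots\ot1_{\mu_m}$. Then every balanced morphism
between the same modules is $\psi z^L$ for a unique $z\in Z_S$.
\end{prop}

\pf
(i) The balanced morphisms are the 0--cocycles of the double cobar complex
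$$
\Hom\big(L_{\mu+\nu},\ Q^{\ot i}\ot L_\mu\ot Q^{\ot j}\ot L_\nu\big),
\qquad i,j\geq0.
$$
Apply (\ref{eq:cobar}) first in $j$ and then in $i$. It shows that the total
complex, reduced modulo $\hbar$, has no cohomology in positive degrees. So a
0--cocycle modulo $\hbar^2$ extends to a 0--cocycle. The stated formula is such
a cocycle by \ref{prop:coaction}, all the first order terms being again
$\frac12(\Pi^{12}+\Pi^{13}+\Pi^{23})$.

(ii) Modulo $\hbar$, the vectors $u\in L_\mu$ with $\rho(u)=1_Q\ot u$ are the
multiples of $1_\mu$ by $\OO\ot S$. Applying this to one factor after another,
we see that a balanced morphism sends the generator, modulo $\hbar$, to
$f\,1_{\mu_1}\ot\dots\ot1_{\mu_m}$ for some $f\in\OO\ot S$. Subtract
$\psi f^L$, divide by $\hbar$, and repeat.
\boom

Take $m=1$ in (ii). It shows that on $L_\mu$ we have $z^R=(\tau_\mu z)^L$ for a
unique automorphism $\tau_\mu$ of $Z_S$. Balancedness gives
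\begin{equation}\label{eq:bal}
\phi z^L=(z^L\ot1)\phi,\qquad (z^R\ot1)\phi=(1\ot z^L)\phi,\qquad
(1\ot z^R)\phi=\phi z^R,
\end{equation}
and hence $\tau_{\mu+\nu}=\tau_\mu\tau_\nu$. By \ref{prop:coaction} and
(\ref{eq:anchor}), $\tau_\mu\equiv1+\hbar\da_\mu\bmod\hbar^2$. Now
$\log\tau_\mu$ is additive in $\mu$ and polynomial in each order, so it is
linear. We may therefore write
\begin{equation}\label{eq:tau}
\tau_\mu=\exp(\hbar\theta_\mu),\qquad \theta_\mu\equiv\da_\mu\bmod\hbar,
\end{equation}
where the $\theta_\mu$ commute and depend linearly on $\mu$.

Next take $m=3$. There is a unique $w(\mu,\nu,\kappa)\in\hbar Z_S$ such that
\begin{equation}\label{eq:w}
\Phi\,(\phi_{\mu,\nu}\ot1)\phi_{\mu+\nu,\kappa}
=(1\ot\phi_{\nu,\kappa})\phi_{\mu,\nu+\kappa}\,(e^{w})^L,
\end{equation}
and (i) shows that $w\equiv0\bmod\hbar^2$.

Let $C^\bullet$ be the complex of polynomial cochains on the additive group
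$\h^*$, with values in $Z$ and with the action $\tau$. Thus
$C^k=(\OO\ot S(\h)^{\ot k})[[\hbar]]$, and for example
$$
\delta\gamma(\mu,\nu,\kappa)=\tau_\mu\gamma(\nu,\kappa)-\gamma(\mu+\nu,\kappa)
+\gamma(\mu,\nu+\kappa)-\gamma(\mu,\nu).
$$
The pentagon axiom, with (\ref{eq:bal}) and the case $m=4$ of (ii), gives
$\delta w=0$. Replacing $\phi$ by $\phi\,(e^\gamma)^L$, for
$\gamma\in\hbar C^2$, replaces $w$ by $w-\delta\gamma$.

It will be convenient to express this in terms of vectors. Let $Z$ act on
$V[\mu][[\hbar]]=\Hom(L_\mu,V)$ by $z\cdot v=v\,z^L$. Modulo $\hbar$ this is the
usual action of $\OO$. Put $u*v=(u\ot v)\phi$. Both operations commute with
morphisms of modules. For $u,v,y$ of weights $\mu,\nu,\kappa$, equations
(\ref{eq:bal}) and (\ref{eq:w}) give
\begin{equation}\label{eq:star}
\begin{gathered}
(z\cdot u)*v=z\cdot(u*v),\qquad u*(z\cdot v)=\tau_\mu(z)\cdot(u*v),\\
\Phi((u*v)*y)=e^{w(\mu,\nu,\kappa)}\cdot(u*(v*y)).
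\end{gathered}
\end{equation}

\section{REMOVAL OF THE TWO OBSTRUCTIONS}\label{sect:obs}

We must make the $\tau_\mu$ into translations and remove $w$. Either of the
following hypotheses suffices. The first places no restriction on $\OO$.
\begin{itemize}
\item[(R)] $\g$ has a finite dimensional module on which $\h$ acts faithfully
and diagonalizably.
\item[(L)] The de Rham complex $(\OO\ot\bigwedge^\bullet\h,\ \sum x_i\wedge\da_i)$
has no cohomology in degrees $1$ and $3$.
\end{itemize}

\begin{thm}\label{thm:obs}
Assume {\rm(R)} or {\rm(L)}. Then

{\rm(i)} there are $\hat\la_j\in Z$, congruent to $\la_j$ modulo $\hbar$, with
$\tau_\mu\hat\la_j=\hat\la_j+\hbar\mu(x_j)$;

{\rm(ii)} $w=\delta\gamma$ for some $\gamma\in\hbar C^2$.
\end{thm}

The proof occupies the rest of the section. We use two standard facts.
Firstly, a map between complexes of $\hbar$--adically complete torsion--free
modules is a quasi--isomorphism if it is so modulo $\hbar$. Secondly,
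$C^\bullet/\hbar C^\bullet$ is the cobar complex of a polynomial coalgebra, and
its cohomology is $\OO\ot\bigwedge^\bullet\h$, represented by the alternating
multilinear cochains.

Suppose first that (L) holds. The Koszul complex
$(Z\ot\bigwedge^\bullet\h,d_\theta)$ of the commuting operators $\theta_\mu$
reduces to the de Rham complex modulo $\hbar$, so it too has $H^1=H^3=0$. The
constant cochain $\mu\mapsto\mu(x_j)$ is a cocycle, and is congruent to
$d_\theta\la_j$. Correcting $\la_j$ order by order gives (i).

Taking the alternating multilinear part of a cochain defines a map from
$C^\bullet$ to $(Z\ot\bigwedge^\bullet\h,\hbar d_\theta)$, which is a
quasi--isomorphism. It sends $w/\hbar^2$ to a $d_\theta$--cocycle, say
$d_\theta\eta$, and hence sends $w/\hbar$ to the coboundary
$\hbar d_\theta\eta$. This gives (ii).

From now on assume (R), and let $V_0$ be the module which it provides. Give
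$\h^*$ a total order compatible with addition. The highest weight of
$\bigwedge^kV_0$ is the sum of the $k$ largest weights of $V_0$, and these sums
span $\h^*$. So we can choose exterior powers whose highest weights
$\mu_1,\dots,\mu_n$ form a basis of $\h^*$. Tensored with $\OO$ they become
modules over $E$, and hence, through $p$, modules $V_1,\dots,V_n$ over $A$.

\subsection{The translations}

Put $\sigma_i=\mu_1+\dots+\mu_i$ and $\sigma=\sigma_n$, and let
$V=V_1\ot\dots\ot V_n$, which has highest weight $\sigma$. The constant vectors
in $V[\sigma]$ form a module over the centralizer of $\h$ in $\g$. Let the
negative weight spaces of $\g$ act on it by zero, induce to $\g$, and tensor
with $\OO$. This gives a module $W$ with lowest weight $\sigma$ and
$W[\sigma]=V[\sigma]$.

We need the following consequence of PBW. If a module $V'$ has a basis of
weight vectors $v_k$, of weights $\nu_k$, then
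\begin{equation}\label{eq:tensor}
\bigoplus_kL_{\mu+\nu_k}\to L_\mu\ot V',\qquad
1_{\mu+\nu_k}\mapsto1_\mu\ot v_k,
\end{equation}
is an isomorphism, as one sees on the associated graded modules. So a morphism
$f\colon Q\ot V\to W$ is determined by $\bar f(v)=f(1_Q\ot v)$, which is an
arbitrary $\OO$--linear map preserving weights. Since $V$ and $W$ have only the
weight $\sigma$ in common,
$$
Y:=\Hom_\UU(Q\ot V,W)=\End_\OO(V[\sigma]).
$$
This is a free $\OO$--module of finite nonzero rank.

Regard $Q\ot V$ as the object
$X=M_+\ot((\cdots(M_-\ot V_1)\ot\cdots)\ot V_n)$ of $\CC$. Number the factor
$M_-$ as $0$, and put
$$
D_i=\sum_{0\leq a<b\leq i}\Omega^{ab}.
$$
Then $D_i$ commutes with each $\Omega^{ab}$ for $a,b\leq i$. In particular the
$D_i$ commute with one another. Let $\nabla_i$ be the operator
$f\mapsto-fD_i$ on $Y$.

\begin{lem}
$\nabla_i(g\bar f)=g\nabla_i\bar f+(\da_{\sigma_i}g)\bar f$ for $g\in\OO$.
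Thus the $\nabla_i$ define a flat connection on $Y$.
\end{lem}

\pf
The terms of $D_i$ with $a\geq1$ act $\OO$--linearly on $Y$. Let
$v=v_1\ot\dots\ot v_n$ be a product of constant highest weight vectors, and let
$v^{(j)}$ be obtained from it by replacing $v_b$ with $a^jv_b$. Since $A_\pm$
annihilates $1_\pm$,
$$
\Omega^{0b}(1_Q\ot v)=\sum_j a_j1_Q\ot v^{(j)}.
$$
The value of $f$ on this is
$\sum_j\big(a_j(\bar f(v^{(j)}))-\bar f(a_jv^{(j)})\big)$. Replacing $\bar f$ by
$g\bar f$ produces the extra term $\sum_j a_j(g)\bar f(v^{(j)})$. By
(\ref{eq:anchor}) this equals $-(\da_{\mu_b}g)\bar f(v)$. Now sum over
$b\leq i$.
\boom

For $z\in Z$, transport the endomorphism $z^L\ot1$ of $Q\ot V$ to $X$ by the
associators. Let $[z]$ be the operator on $Y[[\hbar]]$ obtained by precomposing
with it. Modulo $\hbar$ this is multiplication by $z$.

In each order $[z]$ is a differential operator. Indeed any endomorphism $e$ of
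the $\UU$--module $Q\ot V$ satisfies $e(1_Q\ot v)=\sum u_k(1_Q\ot v_k)$, for
finitely many $u_k\in\UU$ and constant vectors $v_k$. So
$\overline{fe}(v)=\sum u_k\bar f(v_k)$, and $\UU$ acts on $W$ by differential
operators.

\begin{lem}\label{lem:key}
$[\tau_{\sigma_i}z]=e^{\hbar\nabla_i}\,[z]\,e^{-\hbar\nabla_i}$.
\end{lem}

\pf
Write $V'=V_1\ot\dots\ot V_i$ and $V''=V_{i+1}\ot\dots\ot V_n$, and apply
Lemma~\ref{lem:mono} to $Q\ot V'$. On $M_+\ot(M_-\ot V')$ we have
$m_{V'}=\exp(\hbar\sum_{1\leq b\leq i}\Omega^{0b})$. The remaining terms of
$D_i$ form an endomorphism of $V'$, so they commute with $z^L$ and with
$m_{V'}$. Therefore
\begin{equation}\label{eq:conj}
z^R=e^{\hbar D_i}z^Le^{-\hbar D_i}\qquad\mbox{on }Q\ot V'.
\end{equation}
Tensor this with $V''$ and transport it to $X$. The operator $D_i$ is
unchanged, since it commutes with the associators involved. Precomposition with
the right side of (\ref{eq:conj}) is then
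$e^{\hbar\nabla_i}[z]e^{-\hbar\nabla_i}$.

For the left side, choose a weight basis $v_k\in V'[\nu_k]$. The colinear maps
$(1\ot v_k)\rho$ give a morphism $\bigoplus L_{\nu_k}\to Q\ot V'$, which is an
isomorphism by (\ref{eq:tensor}). On the $k$th summand
$z^R=(\tau_{\nu_k}z)^L$. The weights of $V''$ are at most $\sigma-\sigma_i$ and
those of $W$ are at least $\sigma$. So (\ref{eq:tensor}) also shows that
$\Hom(L_{\nu_k}\ot V'',W)=0$ unless $\nu_k=\sigma_i$. Precomposition with
$z^R\ot1$ is therefore $[\tau_{\sigma_i}z]$.
\boom

The $\sigma_i$ form a basis of $\h^*$, so every differential operator on $Y$ is
uniquely of the form $G=\sum_\alpha G_\alpha\nabla^\alpha$ with
$G_\alpha\in\End_\OO(Y)$. Put
$$
\chi(G)=\mathrm{tr}(G_0)/\mathrm{rank}\,Y.
$$
Because the $\nabla_i$ commute,
$[\nabla_i,G]=\sum[\nabla_i,G_\alpha]\nabla^\alpha$. Hence
$\chi([\nabla_i,G])=\da_{\sigma_i}\chi(G)$.

Define $s\colon Z\to\OO[[\hbar]]$ by $s(z)=\chi([z])$. This map is
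$\C[[\hbar]]$--linear, is the identity modulo $\hbar$, and has $s(1)=1$. By
\ref{lem:key}, $s\tau_{\sigma_i}=\exp(\hbar\da_{\sigma_i})s$. Taking logarithms
and using the linearity in (\ref{eq:tau}), we get $s\theta_\mu=\da_\mu s$ for
all $\mu$. So $\hat\la_j=s^{-1}(\la_j)$ satisfies \ref{thm:obs}(i).

\subsection{The cocycle}

For $m\in\N^n$ put $V^m=V_1^{\ot m_1}\ot\dots\ot V_n^{\ot m_n}$. We identify
$m$ with the highest weight $\sum m_i\mu_i$ of this module. The products of
constant highest weight vectors form a basis of $V^m[m]$ over $\OO$. They
therefore form a basis of $V^m[m][[\hbar]]$ over the commutative ring $Z$. Let
$d_m$ be the rank.

Identify $V^m\ot V^{m'}$ with $V^{m+m'}$ by the shuffle permutation. This is a
morphism of modules, and these identifications are associative. The
$*$--products of basis vectors are then given by a square matrix $K_{m,m'}$
over $Z$, congruent to the identity modulo $\hbar$. By (\ref{eq:star}),
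$$
\Phi\,K_{m+m',m''}\,(K_{m,m'}\ot1)
=e^{w(m,m',m'')}\,K_{m,m'+m''}\,(1\ot\tau_mK_{m',m''}).
$$
The operators $\Omega^{12}$ and $\Omega^{23}$ are morphisms of modules, so they
act $Z$--linearly on the highest weight space. Since $\log\Phi$ is a sum of
commutators in them, $\Phi$ has determinant $1$ there. Take the logarithm of
the determinant of each side and divide by $d_md_{m'}d_{m''}$. We obtain
$$
w=\delta\gamma_0\ \mbox{ on }\N^n,\qquad\mbox{where}\quad
\gamma_0(m,m')=-\frac{\log\det K_{m,m'}}{d_md_{m'}}\in\hbar Z.
$$

Consider the restriction map from $C^\bullet$ to the complex of all
$Z$--valued cochains on the monoid $\N^n$. Modulo $\hbar$ the action is
trivial. The Koszul resolution for the monoid algebra then shows that the
cohomology of the second complex is also represented by the alternating
multilinear cochains. As the $\mu_i$ are a basis of $\h^*$, restriction is a
quasi--isomorphism modulo $\hbar$, and so is a quasi--isomorphism. It sends the
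cocycle $w/\hbar$ to a coboundary. Hence $w/\hbar$ is a coboundary in
$C^\bullet$.

This completes the proof of Theorem~\ref{thm:obs}.
\boom

\section{THE QUANTUM DYNAMICAL $R$--MATRIX}\label{sect:R}

Assume (R) or (L), and use \ref{thm:obs}(ii) to rescale $\phi$ so that $w=0$.
For generic $\mu$, the endomorphisms of $L_\mu=\UU$ are the right
multiplications by elements of $\UU^\h[[\hbar]]$. Let $u_j\equiv\la_j$ be the
commuting elements which correspond to the $\hat\la_j^L$.

\begin{lem}
An element of $1+\hbar\,\UU^\h[[\hbar]]$ conjugates every $u_j$ to $\la_j$.
\end{lem}

\pf
Let $e_i\in A$ be lifts of the $\da_i$ of weight zero. By PBW,
$\UU^\h=\bigoplus_\alpha U(\dd)^\h e^\alpha$, and $u\mapsto[u,\la_j]$ is formal
differentiation with respect to $e_j$. Suppose that
$u_j\equiv\la_j+\hbar^ky_j\bmod\hbar^{k+1}$. Commutativity gives
$[y_i,\la_j]=[y_j,\la_i]$. By the Poincar\'e lemma for polynomials there is
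$y\in\UU^\h$ with $y_j=[y,\la_j]$ for all $j$. Conjugate by $1-\hbar^ky$ and
continue.
\boom

Transport $\rho$ and $\phi$ by this automorphism of $L_\mu$. Then
$\hat\la_j^L$ is right multiplication by $\la_j$, and $\hat\la_j^R$ is right
multiplication by $\la_j+\hbar x_j$.

Let $F=\phi(1)\in(\UU\ot\UU)[[\hbar]]$, an element of weight zero. The formula
$u*v=F(u\ot v)$ now defines a product for vectors in arbitrary modules. It
commutes with morphisms, and $\Phi((u*v)*y)=u*(v*y)$. By (\ref{eq:bal}),
$$
F(\la_j\ot1)=\la_jF,\qquad F(1\ot\la_j)=\la_jF+\hbar F(x_j\ot1).
$$
Apply $p$, and write the image of $F$ as
$\sum J_{\alpha\alpha'}\,\da^\alpha\ot\da^{\alpha'}$ with
$J_{\alpha\alpha'}\in(\OO\ot U(\g)\ot U(\g))[[\hbar]]$. The first equation says
that only $\alpha=0$ occurs. The second determines every coefficient from
$J=J_{00}$, and gives
\begin{equation}\label{eq:FJ}
(p\ot p)F=J\exp\Big(\hbar\sum x_i\ot\da_i\Big).
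\end{equation}
This is the form of twist considered by Xu \cite{Xu1}.

Let $\mathcal V$ be the regular $\g$--module tensored with $\OO$. On
$\mathcal V\ot\mathcal V$ the morphism $\Omega$ acts as $t$. Evaluating the
associativity of $*$ on constant vectors gives
\begin{equation}\label{eq:twist}
\Phi(\hbar t^{12},\hbar t^{23})\,J^{12,3}(\la)J^{12}(\la)
=J^{1,23}(\la)J^{23}(\la+\hbar h^{(1)}),
\end{equation}
where a repeated index such as $12$ denotes the coproduct of $U(\g)$. The fact
that $*$ commutes with $\Omega$ gives
\begin{equation}\label{eq:nat}
t^{12}J^{12,3}=J^{12,3}t^{12},\qquad
t^{23}(\la)J^{1,23}=J^{1,23}t^{23}(\la+\hbar h^{(1)}).
\end{equation}

\begin{prop}\label{prop:R}
If $J\equiv1\bmod\hbar$ has weight zero and satisfies {\rm(\ref{eq:twist})} and
{\rm(\ref{eq:nat})}, then $R=(J^{21})^{-1}e^{\hbar t/2}J$ satisfies
{\rm(\ref{eq:Q})}.
\end{prop}

\pf
Put $\check R=PR=J^{-1}\beta J$ and $J_3=J^{12,3}J^{12}$, acting on tensor
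powers of $\mathcal V$. The hypotheses give
$$
\beta^{12}J_3=J_3\check R^{12}(\la),\qquad
\Phi^{-1}\beta^{23}\Phi\,J_3=J_3\check R^{23}(\la+\hbar h^{(1)}).
$$
The operators $\beta^{12}$ and $\Phi^{-1}\beta^{23}\Phi$ satisfy the braid
relation, since $\CC$ is braided. So $\check R^{12}(\la)$ and
$\check R^{23}(\la+\hbar h^{(1)})$ do also. Moving the flips to the left turns
this relation into (\ref{eq:Q}).
\boom

It remains to adjust the classical limit. We began with
$F\equiv1+\hbar\Pi/2$. Conjugation changes the first order term by a symmetric
element. Rescaling changes it by the first order term of $\gamma$. Since
$w\equiv0\bmod\hbar^2$, that term is a 2--cocycle of
$C^\bullet/\hbar C^\bullet$, and so its antisymmetrization $\varpi$ lies in
$\OO\ot\bigwedge^2\h$. By Condition~III and (\ref{eq:FJ}),
$$
R\equiv1+\hbar(r+\varpi)\mod\hbar^2.
$$
Thus $r$ and $r+\varpi$ both satisfy (\ref{eq:C}). The commutators involving
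$\varpi$ cancel, because $r$ has weight zero. What remains says that $\varpi$
is a closed 2--form.

Closed 2--forms can be quantized (compare \cite{EV2}). Define
$b\in(\OO\ot S(\h)\ot S(\h))[[\hbar]]$, as a function of two weights, by
$$
b(\mu,\nu)=-\hbar\int_{0\leq s'\leq s\leq1}
\varpi(\la+\hbar s\mu+\hbar s'\nu)(\mu,\nu)\,ds\,ds',
$$
the integrand being expanded by Taylor's formula. Stokes' theorem, for the
tetrahedron with vertices
$\la,\ \la+\hbar\mu,\ \la+\hbar(\mu+\nu),\ \la+\hbar(\mu+\nu+\kappa)$, gives
\begin{equation}\label{eq:b}
b(\mu+\nu,\kappa)+b(\mu,\nu)=b(\mu,\nu+\kappa)+e^{\hbar\da_\mu}b(\nu,\kappa).
\end{equation}
As $J$ and $t$ have weight zero, (\ref{eq:twist}) and (\ref{eq:nat}) remain
true for $Je^b$. Since $b\equiv-\hbar\varpi/2\bmod\hbar^2$, the classical limit
is now $r$.

Finally, let $\varepsilon$ be the counit of $U(\g)$ and put
$f=(\varepsilon\ot\varepsilon)J$. Applying $1\ot\varepsilon\ot1$ to
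(\ref{eq:twist}) shows that $(\varepsilon\ot1)J=f$ and
$(1\ot\varepsilon)J=f(\la+\hbar h)$. The cochain $-\log f(\la+\hbar\mu)$ also
satisfies (\ref{eq:b}). Multiplying $J$ by its exponential makes both counits
equal to $1$, and does not alter the classical limit. Altogether we have proved
the following.

\begin{thm}\label{thm:twist}
Let $r$ be a classical dynamical $r$--matrix, with $t=r+r^{21}$. Assume
{\rm(F)} or {\rm(C)}, and assume {\rm(R)} or {\rm(L)}. Then there is
$$
J\in\big(\OO\ot(U(\g)\ot U(\g))^\h\big)[[\hbar]],\qquad J\equiv1\bmod\hbar,
\qquad(\varepsilon\ot1)J=(1\ot\varepsilon)J=1,
$$
which satisfies the dynamical twist equation {\rm(\ref{eq:twist})}, and for
which $R=(J^{21})^{-1}e^{\hbar t/2}J$ is a solution of {\rm(\ref{eq:Q})} with
$R\equiv1+\hbar r\bmod\hbar^2$.
\end{thm}

The conjecture of \cite{E02} is the case of (F) and (R).

\begin{thm}\label{thm:conj}
Let $\h$ be a finite dimensional abelian Lie algebra and $V$ a finite
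dimensional diagonalizable $\h$--module. Let $r$ be a meromorphic function on
$\h^*$, or on a connected open subset of $\h^*$, which takes values in
$\End_\h(V\ot V)$ and satisfies {\rm(\ref{eq:C})}. Then {\rm(\ref{eq:Q})} has a
solution
$$
R=1+\hbar r+\sum_{k\geq2}\hbar^kR_k
$$
in which each $R_k$ is meromorphic on the same set, with values in
$\End_\h(V\ot V)$. If $r$ is rational, the $R_k$ may be taken rational. If
$r^{21}=-r$, one may also take $R^{21}R=1$.
\end{thm}

\pf
Choose a basis of $\h$ so that $x_1,\dots,x_n$ map to a basis of its image in
$\g=\mathfrak{gl}(V)$ and the other elements act by zero. Only
$\da_1,\dots,\da_n$ occur in (\ref{eq:C}) and (\ref{eq:Q}), so we may replace
$\h$ by its image and regard the other coordinates as parameters. Let $\OO$ be
the field of meromorphic, or of rational, functions. Then (F) and (R) hold.
Apply \ref{thm:twist} and the representation $U(\g)\to\End(V)$. For $t=0$ we
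have $R=(J^{21})^{-1}J$, which gives the last statement.
\boom

In case (C) no division in $\OO$ was needed. We may therefore apply the
construction to the generic solution.

\begin{thm}\label{thm:univ}
Assume {\rm(R)} and fix $t\in(S^2\g)^\g$. There are polynomials $J_k$ in $\la$,
the coefficients of $r$ and their derivatives, with values in
$(U(\g)\ot U(\g))^\h$, such that $J=1+\sum\hbar^kJ_k$ satisfies the conclusions
of {\rm\ref{thm:twist}} for every classical dynamical $r$--matrix with symmetric
part $t$. In particular $J$ and $R$ are holomorphic wherever $r$ is.
\end{thm}

\pf
Form the free commutative differential algebra over $\C[\la_1,\dots,\la_n]$ on
the coefficients of an element $r$ of $(\g\ot\g)^\h$. Let $\OO$ be its quotient
by the differential ideal generated by (\ref{eq:C}) and $r+r^{21}=t$. Every
solution is the image of this $r$ under a homomorphism of differential
algebras. Apply \ref{thm:twist}, with (C) and (R), over $\OO$.
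\boom

\begin{ex}\rm
Suppose in \ref{thm:conj} that $r+r^{21}$ is the flip $P$ of $V\ot V$. Then
$PR=J^{-1}Pe^{\hbar P/2}J$, so the quantization satisfies the Hecke relation
$(PR-e^{\hbar/2})(PR+e^{-\hbar/2})=0$. This requires no classification of the
solutions $r$.
\end{ex}

When $\h=0$, Conditions I and II describe a Manin triple together with its
canonical element, the algebra $Z$ consists of scalars, and \S\ref{sect:obs} is
empty. The construction then reduces to that of \cite{EK}. In general the
dynamical shifts come from the intersection $A_+\cap A_-$, which is the core
$T^*M$ of the double considered in \cite{Mack}. They measure the difference
between the two sides on which an element of $Z$ may be passed around a module.

\end{document}
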